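# Local convexity is not a uniform invariant, and $L_p$ is not prime for $0<p<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<p<1$ we construct a complemented subspace $Z_p$ of $L_p[0,1]$, containing a copy of $L_p$, such that $L_1\oplus Z_p$ is uniformly homeomorphic to $L_1$. Thus a quasi-Banach space that is uniformly homeomorphic to a Banach space need not be locally convex. The space $Z_p$ is not isomorphic to $L_p$, which answers in the negative Kalton's question whether $L_p$ is prime. In contrast, $\ell_p$ is not uniformly homeomorphic to any $q$-Banach space when $p<q\le1$. This completes the uniform classification of the spaces $\ell_p$, $0<p<\infty$.

## 1. Introduction

Scalars are real and $L_p=L_p[0,1]$. A *$q$-Banach space* is a quasi-Banach space in which $\|\cdot\|^q$ is subadditive. An *$F$-space* is a complete metrizable topological vector space. A *uniform homeomorphism* is a bijection that is uniformly continuous in both directions.

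### The problems and what was known

**Problem 1.** Must a quasi-Banach space that is uniformly homeomorphic to a Banach space be locally convex?

This question goes back to the beginnings of the uniform classification of linear spaces. Bessaga [7] proved that a locally convex $F$-space uniformly homeomorphic to a Banach space is normable. Enflo [8] proved that a locally bounded space uniformly homeomorphic to a Banach space of roundness greater than $1$ is normable. See [4, 6, 17] for background.

Nonlinear equivalences between non-isomorphic spaces are known for Banach spaces [1, 6, 15] and for non-locally convex spaces [4]. None of them connects the two classes.

**Problem 2** (Kalton). Is $L_p$ prime for $0<p<1$? That is, is every infinite-dimensional complemented subspace of $L_p$ isomorphic to $L_p$?

Kalton [11] described all operators on $L_p$ and proved the weaker statement that $L_p$ is primary. See also [12, 13].

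**Problem 3.** Can $\ell_p$ and $\ell_q$ be uniformly homeomorphic for $0<p<q\le1$?

For exponents at least $1$, the uniform classification is due to Lindenstrauss and Enflo (see [6]). Weston [18] distinguished $\ell_p$ from $L_q$ for $0<p,q\le1$. Albiac [2] showed that $\ell_q$ does not bi-Lipschitz embed in $\ell_p$ for $p<q\le 1$, with the usual metrics (see also [3]). That does not exclude a uniform homeomorphism.

To the best of my knowledge, all three problems were open. For a recent account of the nonlinear geometry of quasi-Banach spaces, see [5].

### New results

**Theorem A.** Let $0<p<1$. There are a complemented subspace $Z_p$ of $L_p$ containing an isomorphic copy of $L_p$, a constant $C$, and a bijection $\Phi:L_1\oplus Z_p\to L_1$ such that
$$C^{-1}\big(\|f-f'\|_1+\|z-z'\|_p^p\big)\le\|\Phi(f,z)-\Phi(f',z')\|_1\le C\big(\|f-f'\|_1+\|z-z'\|_p^p\big).$$
In particular, $L_1$ is uniformly homeomorphic to a separable quasi-Banach space that is not locally convex.

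Moreover, $L_1$ is uniformly homeomorphic to an $F$-space that contains $L_0$, and so is neither locally convex nor locally bounded.

**Theorem B.** No complemented subspace of $Z_p$ is isomorphic to $L_p$. Hence $L_p$ is not prime for any $0<p<1$.

**Theorem C.** Let $0<p<q\le1$. Let $X$ be a quasi-Banach space with a bounded linear operator $U:X\to\ell_p$ and a bounded sequence $(x_i)$ such that $Ux_i=e_i$ for all $i$. Let $Y$ be a $q$-Banach space. Then there are no uniformly continuous maps $f:X\to Y$ and $g:Y\to X$ with $g\circ f=\mathrm{id}_X$.

In particular, $\ell_p$ is not uniformly homeomorphic to $\ell_q$, nor to any Banach space.

Theorem A cannot be improved to a bi-Lipschitz equivalence for the quasi-norm. Applying such an equivalence to partial sums would give $\|\sum x_i\|\le C^2\sum\|x_i\|$, which is local convexity.

### Method and credit

A related construction appears in the work of Fang, Gao, Huang and Sukochev [9]. To study isometries of weak $L_p$-spaces, they replace the quasi-norm by an *envelope*. This is either an infimum over decompositions (their $\rho$, Chapter 6, following Peetre) or a supremum over contractions into $L_p$ (their $\kappa$, Chapter 5).

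We use a decomposition envelope to build a new space, charging each piece according to the number of independent variables it depends on. The main point, Lemma 1, is that this infimum is computed up to a constant by one linear map into $L_p$. So the two kinds of envelope agree on our space. Every piece also leaves an unused independent variable available at bounded cost. This resembles the fine splitting used in [9, Chapter 3] to rule out extreme points. The spare variable gives both Theorem A and Theorem B. Theorem C starts from the fact that uniformly continuous maps respect decompositions into small pieces.

We also use the following known ideas:

- approximation spaces of normed abelian groups [16];
- splitting by Lipschitz liftings [1, 10];
- randomized rounding and Pełczyński's decomposition method;
- in Section 5, the comparison of topological dimension with covering numbers from the theory of mean dimension [14].

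Apart from standard measure theory, the only theorems used without proof are Kalton's representation theorem, stated in Section 3, and Brouwer's fixed point theorem.

## 2. The envelope

A *normed group* is an abelian group $H$ with a function $|\cdot|:H\to[0,\infty)$ that is symmetric, subadditive, and vanishes only at $0$. It carries the metric $|h-h'|$. Products carry the sum of the norms. An example is
$$\mathbb R_p=(\mathbb R,\ t\mapsto|t|^p).$$

Let $\Omega=(0,1)^{\mathbb N}$ with product Lebesgue measure, and let $H$ be a complete separable normed group. Let $M(H)$ be the complete normed group of Borel maps $f:\Omega\to H$, modulo null sets, with
$$\|f\|=\int_\Omega|f(\omega)|\,d\omega<\infty.$$
For $n\ge1$, let $M_n(H)$ be the closed subgroup of maps depending only on $\omega_1,\dots,\omega_n$. Put
$$A(H)=\Big\{(f_n)_{n\ge1}: f_n\in M_n(H),\ \ \|(f_n)\|_A:=\sum_n2^n\|f_n\|<\infty\Big\}.$$
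Let $Q:A(H)\to M(H)$ be the summation map, $Q(f_n)=\sum_nf_n$. Let $B(H)$ be its range, with the decomposition envelope
$$\rho(f)=\inf\Big\{\sum_n2^n\|f_n\| : f=\sum_nf_n,\ f_n\in M_n(H)\Big\}.$$
Clearly $\rho(f)\ge2\|f\|$, with equality on $M_1(H)$. So $(B(H),\rho)$ is a normed group.

**Lemma 1.** There are homomorphisms $D_n:M(H)\to M_n(H)$ such that, for all $f\in B(H)$,
$$f=\sum_nD_nf,\qquad \rho(f)\le\sum_n2^n\|D_nf\|\le8\rho(f).\tag{1}$$
Each $D_n$ is a composition operator or a difference of two, given by maps of $\Omega$ that do not depend on $H$.

*Proof.* Fix a measure-preserving Borel map $\gamma:(0,1)\to\Omega$. For $n\ge1$ define
$$\Gamma_n(\omega)=(\omega_1,\dots,\omega_{n-1},\gamma(\omega_n))\in\Omega.$$
Thus the single variable $\omega_n$ supplies all coordinates from the $n$-th on. The map $\Gamma_n$ preserves measure, so $P_nf=f\circ\Gamma_n$ is an isometric homomorphism from $M(H)$ into $M_n(H)$. It is the identity on $M_m(H)$ for $m<n$.

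Set $P_0=0$ and $D_n=P_n-P_{n-1}$. Then $\|D_nf\|\le2\|f\|$, and $D_n$ vanishes on $M_m(H)$ when $n\ge m+2$.

Let $f=\sum_mf_m$ with $(f_m)\in A(H)$. Then
$$\sum_n2^n\|D_nf\|\le\sum_m\sum_{n\le m+1}2^{n+1}\|f_m\|\le8\sum_m2^m\|f_m\|.$$
Taking the infimum gives the last inequality in (1). Also,
$$\Big\|f-\sum_{n\le N}D_nf\Big\|=\|f-P_Nf\|\le2\sum_{m\ge N}\|f_m\|\longrightarrow0.$$
So $f=\sum_nD_nf$ is an admissible decomposition, which gives the other inequality. ∎

Thus $Df=(D_nf)_n$ is a Lipschitz homomorphism $B(H)\to A(H)$ with $QD=\mathrm{id}$. It identifies $B(H)$ with the range of the continuous idempotent $DQ$. In particular, $B(H)$ is complete.

**Definition.** $Z_p=B(\mathbb R_p)$, with the $p$-norm $\rho^{1/p}$.

Let $W$ be the disjoint union of the cubes $(0,1)^n$, $n\ge1$, where the $n$-th cube carries $2^n$ times Lebesgue measure. Then $A(\mathbb R_p)$ is $L_p(W)$ with the functional $\|\cdot\|_p^p$, and $L_p(W)$ is linearly isometric to $L_p$.

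The maps $D$ and $Q$ are linear here. So $D$ identifies $Z_p$ with a complemented subspace of $L_p$, on which $\|\cdot\|_p^p$ is equivalent to $\rho$. Moreover, $Z_p$ contains $M_1(\mathbb R_p)$, a copy of $L_p$.

## 3. Proof of Theorem B

**Kalton's representation theorem** [11]. Let $0<p<1$, and let each of $K,K'$ be $[0,1]$ or $[0,1]^2$ with Lebesgue measure $\lambda$. Let $T:L_p(K)\to L_p(K')$ be a bounded linear operator. Then there are Borel functions $a_m:K'\to\mathbb R$, Borel maps $\sigma_m:K'\to K$ and a constant $C_T$ such that
$$Tf=\sum_m a_m\cdot(f\circ\sigma_m)\quad\text{a.e., for every }f\in L_p(K),$$
and
$$\sum_m\int_{\sigma_m^{-1}(E)}|a_m|^p\,d\lambda\le C_T\,\lambda(E)\quad\text{for every Borel }E\subset K.\tag{2}$$

Let $J:L_p\to L_p([0,1]^2)$ add a dummy variable: $(Jf)(y,u)=f(y)$.

**Lemma 2.** The identity of $L_p$ does not factor through $J$.

*Proof.* Suppose $RJT=\mathrm{id}$ for bounded operators $T:L_p\to L_p$ and $R:L_p([0,1]^2)\to L_p$. Represent $T$ by $(a_m,\sigma_m)$ and $R$ by $(b_n,\tau_n)$. Write $\tau_n(s)=(\eta_n(s),u_n(s))$, and put
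$$c_{nm}(s)=b_n(s)\,a_m(\eta_n(s)).$$
Applying (2) first to $R$ and then to $T$ gives
$$\int_0^1\sum_{n,m}|c_{nm}|^p\le C_R\int_0^1\sum_m|a_m|^p\le C_RC_T.$$
Since $p<1$, it follows that $\sum_{n,m}|c_{nm}(s)|<\infty$ almost everywhere.

Apply $RJTf=f$ to a countable dense subset of $C[0,1]$. For almost every $s$ we obtain an equality of finite signed measures,
$$\delta_s=\sum_{n,m}c_{nm}(s)\,\delta_{\sigma_m(\eta_n(s))}.$$
Evaluate it on the set $\{s\}$. We find indices $n,m$ and a Borel set $E$ of positive measure on which
$$b_n(s)\ne0\quad\text{and}\quad\sigma_m(\eta_n(s))=s.$$
For $s\in E$, the point $\tau_n(s)$ therefore lies on the graph
$$G=\{(y,\,u_n(\sigma_m(y))):y\in[0,1]\}.$$
This Borel set is null by Fubini's theorem. Now (2) for $R$ gives $\int_E|b_n|^p\le C_R\lambda(G)=0$, a contradiction. ∎

**Lemma 3.** The identity of $Z_p$ factors through $J$.

*Proof.* The space $L_p(W\times(0,1))$ consists of the sequences $(f_n)$ with $f_n\in M_{n+1}(\mathbb R_p)$ and $\sum_n2^n\|f_n\|<\infty$. The map $J':L_p(W)\to L_p(W\times(0,1))$ that adds a dummy variable is the inclusion of sequences.

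Summation defines a bounded operator $Q':L_p(W\times(0,1))\to Z_p$, because
$$\rho\Big(\sum_nf_n\Big)\le\sum_n2^{n+1}\|f_n\|.$$
By Lemma 1, $Q'J'D=\mathrm{id}_{Z_p}$.

Finally, multiplying the $n$-th component by $4^{n/p}$ changes the weights $2^n$ to $2^{-n}$ and commutes with $J'$. With these weights, $W$ is a standard atomless probability space, hence isomorphic to $[0,1]$. So $J'$ is isometrically equivalent to $J$. ∎

If $L_p$ were isomorphic to a complemented subspace of $Z_p$, its identity would factor through that of $Z_p$, and so through $J$. This contradicts Lemma 2. Since $Z_p$ is infinite-dimensional and complemented in $L_p$, Theorem B follows. ∎

## 4. Proof of Theorem A

For normed groups, write $H\simeq K$ if there is a bi-Lipschitz bijection $H\to K$ that sends $0$ to $0$. It need not be additive. Call $K$ a *factor* of $H$ if $H\simeq K\times N$ for some normed group $N$. This relation is transitive.

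Suppose that a Lipschitz homomorphism $\pi:H\to K$ has a Lipschitz right inverse $S$ with $S(0)=0$. Then
$$H\simeq K\times\ker\pi.\tag{3}$$
The bijection is $h\mapsto(\pi h,\,h-S\pi h)$, with inverse $(k,z)\mapsto Sk+z$. So both $K$ and $\ker\pi$ are factors of $H$.

### 4.1. Random liftings become liftings

Let $\pi:H\to K$ be a Lipschitz homomorphism of complete separable normed groups. A *random lifting* of $\pi$ is a Borel map $s:K\times(0,1)\to H$ such that, for some constant $C$ and all $k,k',u$,
$$\pi s(k,u)=k,\qquad s(0,u)=0,\qquad\int_0^1|s(k,u)-s(k',u)|\,du\le C|k-k'|.$$

**Lemma 4.** If $\pi$ has a random lifting, then the Lipschitz homomorphism $\pi_*:B(H)\to B(K)$, $\pi_*f=\pi\circ f$, has a Lipschitz right inverse that sends $0$ to $0$.

*Proof.* For $f\in B(K)$ put
$$(S_nf)(\omega)=s\big(D_nf(\omega),\,\omega_{n+1}\big).$$
Since $D_nf$ does not depend on $\omega_{n+1}$, Fubini's theorem gives
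$$\|S_nf-S_nf'\|\le C\|D_n(f-f')\|.$$
Also $S_n0=0$, so $S_nf\in M_{n+1}(H)$. By (1), the series $Sf=\sum_nS_nf$ defines an element of $B(H)$, and
$$\rho(Sf-Sf')\le\sum_n2^{n+1}C\|D_n(f-f')\|\le16C\rho(f-f').$$
Finally, $\pi_*Sf=\sum_nD_nf=f$. ∎

Our random liftings all come from the elementary identity
$$\int_0^1\big|\lfloor a+u\rfloor-\lfloor b+u\rfloor\big|\,du=|a-b|\qquad(a,b\in\mathbb R).\tag{4}$$

### 4.2. From $L_1$ to an integer lattice

Let $I$ be a nonempty countable set with weights $w_i>0$. Put
$$V=\Big\{v\in\mathbb R^I:|v|:=\sum_iw_i|v_i|<\infty\Big\},\qquad\Lambda=V\cap\mathbb Z^I.$$

**Lemma 5.** $B(\Lambda)$ is a factor of $L_1$.

*Proof.* The Banach space $A(V)=L_1(W\times I)$ is linearly isometric to $L_1$. By Lemma 1 and (3), $B(V)$ is a factor of it.

The subgroup $\Lambda$ is closed in $V$, so $V/\Lambda$ with the quotient norm is a complete separable normed group. For $v\in V$ and $u\in(0,1)$, write $\lfloor v+u\rfloor=(\lfloor v_i+u\rfloor)_i$. This vector belongs to $\Lambda$, since
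$$|\lfloor a+u\rfloor|\le\frac{|a|}{\min(u,1-u)}\qquad(a\in\mathbb R).$$
Define
$$s(v+\Lambda,u)=v-\lfloor v+u\rfloor.$$
This does not depend on the representative $v$, and it is Borel because each of its coordinates is. It lies in $v+\Lambda$, and $s(0,u)=0$. By (4),
$$\int_0^1|s(v+\Lambda,u)-s(v'+\Lambda,u)|\,du\le2|v-v'|.$$
Taking the infimum over representatives shows that $s$ is a random lifting of the quotient map $\pi:V\to V/\Lambda$.

By Lemma 4 and (3), $\ker\pi_*$ is a factor of $B(V)$. This kernel consists of the $\Lambda$-valued elements $f$ of $B(V)$. For such $f$, each $D_nf$ is also $\Lambda$-valued. Hence (1) shows that $\ker\pi_*=B(\Lambda)$, with norms that agree within a factor $8$. ∎

### 4.3. From the lattice to $Z_p$

Now take $I=\mathbb Z$ and $w_j=2^{jp}$. Define
$$\pi:\Lambda\to\mathbb R_p,\qquad\pi(v)=\sum_{j\in\mathbb Z}2^jv_j.$$
The $v_j$ are integers, so $\sum_j|2^jv_j|^p\le\sum_j2^{jp}|v_j|$. Hence the series converges absolutely, and $\pi$ is a $1$-Lipschitz homomorphism.

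**Lemma 6.** This homomorphism has a random lifting.

*Proof.* For $t\in\mathbb R$ and $u\in(0,1)$ put
$$r_j(t,u)=\lfloor2^{-j}t+u\rfloor,\qquad s_j=r_j-2r_{j+1},\qquad s=(s_j)_{j\in\mathbb Z}.$$
Since $|r_j-2^{-j}t|<1$, the integer $s_j$ satisfies $|s_j|\le2$. Since $0<u<1$, we have $r_j=0$ for all large $j$. Therefore $s(t,u)\in\Lambda$. The map $s$ is Borel, and $s(0,u)=0$.

The sum defining $\pi s$ telescopes:
$$\sum_{j=-N}^{N}2^js_j=2^{-N}r_{-N}-2^{N+1}r_{N+1}\longrightarrow t.$$

Let $\delta=|t-t'|>0$. By (4) and the bound $|s_j|\le2$,
$$\int_0^1|s_j(t,u)-s_j(t',u)|\,du\le\min(4,\,2^{1-j}\delta).$$
Consequently,
$$\int_0^1|s(t,u)-s(t',u)|\,du\le4\sum_{2^j\le\delta}2^{jp}+2\delta\sum_{2^j>\delta}2^{j(p-1)}\le C_p\,\delta^p,$$
where
$$C_p=\frac4{1-2^{-p}}+\frac2{1-2^{p-1}}.$$
Both geometric series converge because $0<p<1$. ∎

By Lemma 4 and (3), $Z_p=B(\mathbb R_p)$ is a factor of $B(\Lambda)$. By Lemma 5, it is a factor of $L_1$.

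### 4.4. Absorption

Suppose $L_1\simeq Z\times N$. The bijection fixes the origin, so it can be applied coordinatewise to $\ell_1$-sums. This gives
$$L_1\simeq\ell_1(L_1)\simeq\ell_1(Z)\times\ell_1(N)\simeq Z\times\ell_1(Z)\times\ell_1(N)\simeq Z\times L_1.\tag{5}$$

Taking $Z=Z_p$ gives the map $\Phi$ of Theorem A. The metric $\|f-f'\|_1+\|z-z'\|_p^p$ is translation invariant and induces the topology of $L_1\oplus Z_p$. Hence $\Phi$ is a uniform homeomorphism. The space $L_1\oplus Z_p$ contains $L_p$, so it is not locally convex.

### 4.5. An example that is not locally bounded

Keep $p,\Lambda,\pi,s$ from Section 4.3, and let
$$\mathbb R_0=(\mathbb R,\ t\mapsto\min(1,|t|^p)).$$
Let $\Lambda'$ be the group of finitely supported integer sequences on $\mathbb Z$, with the $\ell_1$-norm. Then $\Lambda\times\Lambda'$ is a lattice of the kind considered in Lemma 5. Define
$$\pi_0:\Lambda\times\Lambda'\to\mathbb R_0,\qquad\pi_0(v,v')=\pi(v)+\sum_kk\,v'_k.$$
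This homomorphism is $1$-Lipschitz, since $|v'|\ge1$ whenever $v'\ne0$.

For $u,u'\in(0,1)$ put
$$s_0(t;u,u')=\big(s(t-k,u'),\ e_k-e_0\big),\qquad k=\lfloor t+u\rfloor.$$
Then $\pi_0s_0(t;u,u')=t$ and $s_0(0;u,u')=0$.

Let $\delta=|t-t'|$ and $k'=\lfloor t'+u\rfloor$. Both $t-k$ and $t'-k'$ lie in $[-u,1-u)$. So the average over $u'$ of $|s_0(t;u,u')-s_0(t';u,u')|$ is at most $C_p\min(1,\delta^p)$ if $k=k'$, and at most $C_p+2$ otherwise. By (4), the second case has probability at most $\min(1,\delta)$. The full average is therefore at most $(2C_p+2)\min(1,\delta^p)$.

Generating $(u,u')$ from one uniform variable gives a random lifting of $\pi_0$. By Lemmas 4 and 5, together with (3) and (5), the group $Z_0=B(\mathbb R_0)$ satisfies
$$L_1\simeq L_1\times Z_0.$$

Now $Z_0$ is a vector space, and it is complete. We have $\rho(af)\le\rho(f)$ for $|a|\le1$, and $\rho(af)\to0$ as $a\to0$ by dominated convergence. So $Z_0$ is an $F$-space. It contains $M_1(\mathbb R_0)$, which is $L_0$ with the topology of convergence in measure. This completes the proof of Theorem A. ∎

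## 5. Proof of Theorem C

Suppose that $f$ and $g$ exist. We construct a map of the cube $[0,1]^n$ that is close to the identity but whose image is too small.

Write $d(x)=\sum_i|x_i|^p$ on $\ell_p$ and $|y|=\|y\|^q$ on $Y$. Put $h=U\circ g$. By uniform continuity and subdivision of segments, there is $C>0$ such that
$$|y-y'|\le1\ \Longrightarrow\ d(h(y)-h(y'))\le C.\tag{6}$$
If $k$ divides $n$, then grouping terms into blocks of $k$ gives the decomposition estimate
$$y-y'=\sum_{i=1}^nz_i,\quad|z_i|\le\frac1k\quad\Longrightarrow\quad d(h(y)-h(y'))\le\frac{Cn}k.\tag{7}$$

Fix $\varepsilon>0$ with $1-3\varepsilon>p/q$, and an integer $k\ge2C/\varepsilon$. Using the uniform continuity of $f$ and the boundedness of $(x_i)$, fix an integer $m\ge2/\varepsilon$ such that
$$|f(x+x_i/m)-f(x)|\le1/k\qquad\text{for all }x\in X\text{ and all }i.$$
Let $n$ be a large multiple of $k$. For $t\in[0,1]^n$ put $\varphi(t)=f(\sum_it_ix_i)$, so that $h(\varphi(t))=(t,0,0,\dots)$.

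**Step 1: a map close to the identity.** Divide $[0,1]^n$ into cubes of side $1/m$. Use the standard triangulation, which divides each of them into $n!$ simplices. Each simplex has vertices $v_0,\dots,v_n$ with $v_i-v_{i-1}=e_{\nu(i)}/m$ for some permutation $\nu$. Its points are
$$t=v_0+\sum_i\theta_i(v_i-v_{i-1}),\qquad1\ge\theta_1\ge\dots\ge\theta_n\ge0.$$

Let $F:[0,1]^n\to Y$ be the continuous map that agrees with $\varphi$ at the vertices and is affine on each simplex. On the simplex above,
$$F(t)=\varphi(v_0)+\sum_i\theta_iz_i,\qquad z_i=\varphi(v_i)-\varphi(v_{i-1}),\qquad|z_i|\le1/k.\tag{8}$$

Let $c$ be the map that keeps the first $n$ coordinates of a sequence and replaces each by the nearest point of $[0,1]$. It does not increase $d$-distances. Put
$$G=c\circ h\circ F:[0,1]^n\to[0,1]^n.$$
By (7) and (8), $d(G(t)-v_0)\le Cn/k$. Since $|a|\le|a|^p$ for $|a|\le1$, we get
$$\|G(t)-t\|_1\le\frac{Cn}k+\frac nm\le\varepsilon n.\tag{9}$$
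Let $K=G([0,1]^n)$, a compact set.

**Step 2: $K$ has a small cover.** Let $N=\lceil n^{1/q}\rceil\ge n$. Partition each simplex according to the value of $(\lfloor N\theta_i\rfloor)_{i\le n}$. This is a non-increasing sequence in $\{0,\dots,N\}$, so the number of pieces is at most
$$\binom{N+n}{n}\le\frac{(2N)^n}{n!}.$$
If $t,t'$ lie in the same piece, then (8) gives $|F(t)-F(t')|\le nN^{-q}\le1$. There are $m^nn!$ simplices. By (6), $K$ is covered by at most $(2mN)^n$ sets of $d$-diameter at most $C$.

**Step 3: $K$ has large coordinate projections.** Put $r=\lceil(1-3\varepsilon)n\rceil$, and let $a\in[\frac13,\frac23]^n$. By Brouwer's theorem there is $t\in[0,1]^n$ with
$$t=c\big(t+a-G(t)\big).$$
If $G(t)_i<a_i$, then $t_i=1$. If $G(t)_i>a_i$, then $t_i=0$. In either case $|G(t)_i-t_i|\ge\frac13$. By (9), this happens for at most $3\varepsilon n$ indices. Hence $G(t)$ agrees with $a$ in at least $r$ coordinates.

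For $I\subset\{1,\dots,n\}$, let $K_I$ be the projection of $K$ to $\mathbb R^I$. We have shown that every $a\in[\frac13,\frac23]^n$ satisfies $a|_I\in K_I$ for some $I$ of size $r$. Choosing $a$ uniformly at random gives
$$1\le3^r\sum_{|I|=r}\operatorname{vol}_r(K_I).\tag{10}$$

**Step 4: comparison.** Put $\beta=\int_{\mathbb R}e^{-|x|^p}dx$. Then
$$\operatorname{vol}_r\{x\in\mathbb R^r:d(x)\le C\}\le\int_{\mathbb R^r}e^{\,r-r\,d(x)/C}\,dx=(e\beta C^{1/p})^r\,r^{-r/p}.$$
By Step 2, each $K_I$ is covered by at most $(2mN)^n$ translates of this ball. So (10) yields
$$1\le3^r\,2^n\,(2mN)^n\,(e\beta C^{1/p})^r\,r^{-r/p}.$$
The constants $m$, $C$ and $\beta$ do not depend on $n$. Take logarithms, divide by $n\log n$, and let $n\to\infty$. We obtain
$$0\le\frac1q-\frac{1-3\varepsilon}p,$$
contrary to the choice of $\varepsilon$. ∎

## 6. What remains open

Theorem A concerns $L_1\oplus Z_p$. These methods do not decide whether $L_p$ or $Z_p$ is itself uniformly homeomorphic to $L_1$. Lemma 4 relies on the spare variable supplied by Lemma 1, and Lemma 2 shows that no linear construction supplies one for $L_p$.

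## References

1. I. Aharoni and J. Lindenstrauss, *Uniform equivalence between Banach spaces*, Bull. Amer. Math. Soc. 84 (1978).
2. F. Albiac, *Nonlinear structure of some classical quasi-Banach spaces and F-spaces*, J. Math. Anal. Appl. 340 (2008).
3. F. Albiac and F. Baudier, *Embeddability of snowflaked metrics with applications to the nonlinear geometry of the spaces $L_p$ and $\ell_p$ for $0<p<\infty$*, arXiv:1206.3774.
4. F. Albiac and N. J. Kalton, *Lipschitz structure of quasi-Banach spaces*, Israel J. Math. 170 (2009).
5. F. Albiac, J. L. Ansorena and M. Cúth, *Isometries without linear shadows: failure of Figiel's theorem beyond local convexity*, arXiv:2610.07448.
6. Y. Benyamini and J. Lindenstrauss, *Geometric Nonlinear Functional Analysis*, Vol. 1, Amer. Math. Soc., 2000.
7. C. Bessaga, *On topological classification of complete linear metric spaces*, Fund. Math. 56 (1965).
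8. P. Enflo, *Uniform structures and square roots in topological groups I, II*, Israel J. Math. 8 (1970).
9. K. Fang, Y. Gao, J. Huang and F. Sukochev, *Extreme points of the unit balls and isometries of noncommutative quasi-Banach Marcinkiewicz spaces*, arXiv preprint, October 2026.
10. G. Godefroy and N. J. Kalton, *Lipschitz-free Banach spaces*, Studia Math. 159 (2003).
11. N. J. Kalton, *The endomorphisms of $L_p$ $(0\le p\le1)$*, Indiana Univ. Math. J. 27 (1978), 353–381.
12. N. J. Kalton, *Quasi-Banach spaces*, in Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.
13. N. J. Kalton, N. T. Peck and J. W. Roberts, *An F-space Sampler*, Cambridge Univ. Press, 1984.
14. E. Lindenstrauss and B. Weiss, *Mean topological dimension*, Israel J. Math. 115 (2000).
15. OpenAI, *Lipschitz equivalent separable Banach spaces need not be linearly isomorphic*, preprint, September 2026, github.com/openai/math.
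16. J. Peetre and G. Sparr, *Interpolation of normed abelian groups*, Ann. Mat. Pura Appl. 92 (1972).
17. A. Weston, *On the uniform classification of $L_p(\mu)$ spaces*, Proc. Centre Math. Appl. Austral. Nat. Univ. 29 (1992).
18. A. Weston, *Some non-uniformly homeomorphic spaces*, Israel J. Math. 83 (1993).
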